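\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\R{\mathbb R}
\def\N{\mathbb N}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The blowing up property for quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Abstract.} Let $f$ be a quasiregular self-map of $\R^d$ of
transcendental type, or a quasiregular self-map of a closed manifold
whose degree exceeds its inner dilatation. We show that the iterated
images of an open set meeting the Julia set $J(f)$ eventually contain
any compact set of non-exceptional points. Hence $J(f)$ is perfect, has
positive capacity and is the Julia set of every iterate of $f$. This
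proves conjectures of Bergweiler and of Bergweiler and Nicks. We also
obtain an equidistribution theorem for preimages and a lower bound for
entropy. In particular, the entropy of a uniformly quasiregular map of
the sphere is the logarithm of its degree.

\section{Introduction}

Let $d\ge2$ and let $X$ be either $\R^d$ or a closed, connected, oriented
Riemannian manifold of dimension $d$. A continuous map $f:X\to X$ of
class $W^{1,d}_{\rm loc}$ is {\it quasiregular} if there are constants
$K_O$ and $K_I$ such that
\[
 |Df|^d\le K_O\det Df\quad\text{and}\quad \det Df\le K_I\,\ell(Df)^d
\]
almost everywhere, where $\ell(Df)=\min_{|v|=1}|Df\,v|$. The least such
constants are the {\it outer} and {\it inner dilatations}, $K_O(f)$ and
$K_I(f)$. We refer to \cite{Ri} for the theory of these maps. We write
$i(x,f)$ for the local index of $f$ at $x$, and we always count preimages
according to this multiplicity. The iterates $f^n$ satisfy
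$K_I(f^n)\le K_I(f)^n$. If their dilatations are bounded, then $f$ is
{\it uniformly quasiregular}.

We study maps, not necessarily uniformly quasiregular, of two kinds:
\begin{itemize}
\item[(T)] $X=\R^d$ and $f$ is of {\it transcendental type}, that is,
$f$ has an essential singularity at infinity;
\item[(C)] $X$ is closed and $\deg f>K_I(f)$.
\end{itemize}
Maps of $\R^d$ of polynomial type extend to the sphere, and so come under
(C) if their degree is large enough.

Following work of Sun and Yang \cite{SY} in dimension two, an iteration
theory was developed by Bergweiler \cite{B13} in case (C), with $X$ the
sphere, and by Bergweiler and Nicks \cite{BN} in case (T); see also
\cite[Section~10]{BR}. They defined the {\it Julia set} $J(f)$ to consist
of the points $x$ such that
\[
 X\setminus\bigcup_{n\in\N}f^n(U)\ \text{ has capacity zero}
\]
for every neighbourhood $U$ of $x$, and they proved that
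$J(f)\ne\emptyset$. Here capacity means conformal capacity.

For a holomorphic map much more is true. The only points that can be
omitted are those of the finite {\it exceptional set}
\[
 E(f)=\{a: O^-(a)\text{ is finite}\},\quad\text{where }
 O^-(a)=\bigcup_{n\in\N}f^{-n}(a),
\]
and many basic properties of the Julia set follow from this. For
quasiregular maps these properties were proved in \cite{B13} when $f$ is
Lipschitz, with further results when $J(f)$ contains no branch points. In
\cite{BN} they were proved when $d=2$, when $f$ is locally Lipschitz,
when the local index is bounded, and when $f$ does not have the `pits
effect'. They were conjectured to hold in general. In particular, it was
conjectured that $J(f)$ always has positive capacity.

Our main result is that the `blowing up property' holds, in its strong
form, with no extra hypothesis.

\begin{theorem}\label{T1}
Let $f$ be a quasiregular map satisfying {\rm(T)} or {\rm(C)}, let $U$ be
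an open set meeting $J(f)$, and let $L$ be a compact subset of
$X\setminus E(f)$. Then
\[
 f^n(U)\supset L,\quad\text{for all sufficiently large }n.
\]
\end{theorem}

The next result contains the remaining conjectured properties. We put
\[
 \beta(f)=(d-1)\frac{\log\deg f}{\log K_I(f)},
\]
which is to be read as $\infty$ in case (T) and when $K_I(f)=1$.

\begin{theorem}\label{T2}
Let $f$ be a quasiregular map satisfying {\rm(T)} or {\rm(C)}. Then

{\rm(a)} $J(f)\subset\overline{O^-(a)}$ for $a\notin E(f)$, with equality
if also $a\in J(f)$;

{\rm(b)} $J(f)$ is perfect and $J(f^p)=J(f)$ for all $p\in\N$;

{\rm(c)} $J(f)$ has positive capacity. Indeed, if $d-1<\beta<\beta(f)$,
then there are a probability measure $\nu$ on $J(f)$ and $A>0$ such that
\begin{equation}\label{gauge}
 \nu(B(x,r))\le A\left(\log\frac1r\right)^{-\beta},\quad
 \text{for }x\in X,\ 0<r<1.
\end{equation}
\end{theorem}

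Here $B(x,r)$ is the open ball with centre $x$ and radius $r$.

One step of our proof uses an idea of Rippon and Stallard \cite{RS}. For an
entire function, they used circles on which the minimum modulus is large
to obtain curves whose images surround large discs, and they combined
these curves with the blowing up property to show that the escaping set
is connected. We use such surrounding in one case of the proof of the
blowing up property. In Section~3 we show that, in case (T), either
there are large balls which are surrounded many times by the images of
their own boundaries, or there are shells which cover one another many
times. This division into cases is modelled on that in \cite{BN}.

Surrounding gives many preimages only if they are counted with
multiplicity. When $d\ge3$ they may cluster near a large set of branch
points, and this is the difficulty in the conjectures. We overcome it in
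Sections~2 and~4. A small ball in which $N$ preimages cluster can receive
$N$ times its share of mass, but $f$ must then shrink the ball by an
amount which pays for this factor.

The same estimate gives an equidistribution theorem. For rational maps
this is due to Lyubich \cite{Ly} and to Freire, Lopes and Ma\~n\'e
\cite{FLM}.

\begin{theorem}\label{T3}
Let $f$ be a quasiregular map satisfying {\rm(C)}. Then there is a
non-atomic invariant probability measure $\mu$, with support $J(f)$, such
that
\begin{equation}\label{equi}
 \frac1{(\deg f)^n}\sum_{f^n(x)=a}i(x,f^n)\,\delta_x\to\mu
 \quad\text{weakly, as }n\to\infty,
\end{equation}
if and only if $a\notin E(f)$. The convergence is uniform for $a$ in
compact subsets of $X\setminus E(f)$.
\end{theorem}

Next we consider the topological entropy $h(f)$. If $X=\R^d$, then we
take this to be the supremum of the entropies of $f$ on compact forward
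invariant sets. Transcendental entire functions are known to have
infinite entropy; see \cite{BFP} and, for recent developments,
\cite{ABFP}.

\begin{theorem}\label{T4}
Let $f$ be a quasiregular map. If $f$ satisfies {\rm(T)}, then
$h(f)=\infty$. If $f$ satisfies {\rm(C)}, then
$h(f)\ge\log\deg f-\log K_I(f)$.
\end{theorem}

Finally, these results give new information about uniformly quasiregular
maps of closed manifolds. For such maps, Okuyama and Pankka \cite{OP}
proved \eqref{equi} for $a$ outside a set of Hausdorff dimension zero.
Kangasniemi, Okuyama, Pankka and Sahlsten \cite{KOPS} proved that
\begin{equation}\label{upper}
 h(f)\le\log\deg f
\end{equation}
on every closed $X$. They obtained equality, and hence Shub's entropy
conjecture \cite{Sh} for these maps, provided that $X$ is not a rational
homology sphere. We determine the exceptional set in the first result and
remove the restriction in the second.

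\begin{corollary}\label{C5}
Let $X$ be closed and let $f:X\to X$ be uniformly quasiregular, with
$\deg f\ge2$. Then

{\rm(a)} there is a probability measure $\mu$ such that \eqref{equi}
holds precisely when $a$ lies outside the finite set $E(f)$;

{\rm(b)} $\mu$ gives no mass to the branch set of $f$;

{\rm(c)} $h(f)=\log\deg f$.
\end{corollary}

{\it Remark.} The strict inequality in (C) is needed, as we point out in
the final section.

\section{Images of small balls}

We first recall some facts from \cite[Chapters I and II]{Ri}. A
non-constant quasiregular map $g$ is open, discrete and sense-preserving,
and $K_O(g)\le K_I(g)^{d-1}$. Each point $x$ has a neighbourhood in which
$g$ takes no value more than $i(x,g)$ times. The branch set
$B_g=\{x:i(x,g)>1\}$ and its image have measure zero.

We write $\Mod\Gamma$ for the modulus of a path family and $\capa(G,F)$
for the capacity of a condenser. For a spherical shell with radii $r<R$,
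both the capacity and the modulus of the paths crossing the shell are
equal to $\omega(\log(R/r))^{1-d}$, where $\omega$ is the area of the unit
sphere. We use two inequalities
\cite[Theorems II.2.4 and II.10.11]{Ri}, the second of which is due to
Martio \cite{Ma}.

\begin{lemma}\label{ineq}
Let $G\subset\R^d$ be a domain and let $g:G\to\R^d$ be quasiregular and
non-constant.

{\rm(a)} If $g$ takes no value more than $N$ times, then
$\Mod\Gamma\le K_O(g)N\Mod g(\Gamma)$ for every path family $\Gamma$ in
$G$.

{\rm(b)} If $F\subset G$ is compact and each point of $g(F)$ has at least
$N$ preimages in $F$, then
\[
 \capa(g(G),g(F))\le\frac{K_I(g)}N\capa(G,F).
\]
\end{lemma}

It is convenient to label closed balls as follows:
\[
 D(x,t)=\overline B\bigl(x,\exp(-t^{1/(d-1)})\bigr),\quad\text{for }t>0.
\]
The next lemma is a version of Martio's local H\"older estimate; see
\cite[Theorem III.4.7]{Ri}. That estimate involves the index at the
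centre of a ball, whereas ours involves the multiplicity on the whole
ball and is uniform in the centre.

\begin{lemma}\label{holder}
Let $f:X\to X$ be quasiregular and non-constant, let $S\subset X$ be
compact and let $K>K_I(f)$. Then there exists $T>0$ with the following
property. If $x\in S$, $t\ge T$, $N\in\N$ and $f$ takes some value at
least $N$ times in $D(x,t)$, then
\[
 f(D(x,t))\subset D(f(x),Nt/K).
\]
\end{lemma}

\begin{proof}
Take $K_1\in(K_I(f),K)$. Let $g$ denote $f$ written in normal coordinates
centred at $x$ and $f(x)$, so $g(0)=0$. By compactness there are
$\rho,R>0$ and $N_0\in\N$, independent of $x\in S$, such that $g$ maps
$G=B(0,\rho)$ into $B(0,R/2)$, has inner dilatation at most $K_1$ in $G$,
and takes no value more than $N_0$ times in $G$.

Suppose that $r<\rho/3$ and that $g$ takes the value $y$ at least $N$
times in $\overline B(0,r)$. Put
\[
 s=\max_{|z|\le r}|g(z)-y|.
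\]
We claim that there exists $\epsilon\in(0,1/4)$, depending only on $d$,
$K_1$ and $N_0$, such that each component of $g^{-1}(B(y,2\epsilon s))$
which meets $\overline B(0,r)$ lies in $B(0,2r)$.

If such a component does not lie in $B(0,2r)$, then the shell
$\{r<|z|<2r\}$ is crossed by a path on which $|g-y|<2\epsilon s$. Since
$g$ is open, no component of $\{z:|g(z)-y|>s/2\}$ is relatively compact
in $G$. So the shell is also crossed by a path on which $|g-y|>s/2$. The
family of paths joining these two paths within the shell has modulus at
least a constant $c_d>0$, by \cite[Theorem~10.12]{Va}. Hence, by
Lemma~\ref{ineq}(a),
\[
 c_d\le K_1^{d-1}N_0\,\omega\left(\log\frac1{4\epsilon}\right)^{1-d}.
\]
This is false for small $\epsilon$, which proves the claim.

Let $V$ be the union of those components which contain a $y$-point in
$\overline B(0,r)$. Each is mapped properly onto $B(y,2\epsilon s)$, and
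the degrees add up to at least $N$. Thus
$F=V\cap g^{-1}(\overline B(y,\epsilon s))$ is a compact subset of
$B(0,2r)$, and each point of $g(F)=\overline B(y,\epsilon s)$ has at least
$N$ preimages in $F$. Since $g(G)\subset B(y,R)$, Lemma~\ref{ineq}(b)
gives
\[
 \log\frac R{\epsilon s}\ge
 \left(\frac N{K_1}\right)^{1/(d-1)}\log\frac\rho{2r}.
\]
Now $1\le N\le N_0$ and $K_1<K$. So, for all $r$ less than a constant
independent of $x$,
\[
 \log\frac1{2s}\ge\left(\frac NK\right)^{1/(d-1)}\log\frac1r.
\]
As $g(\overline B(0,r))\subset\overline B(0,2s)$, the result follows.
\end{proof}

\begin{lemma}\label{finite}
Let $f:X\to X$ be quasiregular and non-constant. Suppose that $Z$ is a
relatively compact set such that $f(Z)=Z$ and $i(x,f)>K_I(f)$ for all
$x\in Z$. Then $Z$ is finite.
\end{lemma}

\begin{proof}
Let $N$ be the least integer greater than $K_I(f)$, and apply
Lemma~\ref{holder} with $S=\overline Z$ and $K<N$. Cover $Z$ by finitely
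many balls $D(x_j,T)$, $1\le j\le p$, with $x_j\in Z$. Then $Z=f^n(Z)$ is
covered by the $p$ balls $D(f^n(x_j),(N/K)^nT)$. Their radii tend to $0$,
so $Z$ has at most $p$ points.
\end{proof}

In particular, $E(f)$ is finite in case (C). Indeed, if $a\in E(f)$, then
$\{a\}\cup O^-(a)$ is a finite set which contains its own preimage. Since
$f$ is onto, it permutes this set, and each point of the set has just one
preimage. Hence
\begin{equation}\label{Eset}
 f(E(f))=E(f)\quad\text{and}\quad i(x,f)=\deg f,\ \text{ for }x\in E(f),
\end{equation}
and Lemma~\ref{finite} applies. Note that \eqref{Eset} holds for every
non-constant quasiregular self-map of a closed manifold.

\section{Surrounding spheres and covering sets}

We call a compact set $Q\subset X$ an {\it $m$-fold covering set} if it
has non-empty interior and each point of $Q$ has at least $m$ preimages
in $Q$. In case (C), the whole of $X$ is such a set, with $m=\deg f$. In
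this section we find covering sets in case (T).

We need four known results. Part (a) below is Rickman's Picard theorem
\cite[Chapter IV]{Ri}, and it shows that $E(f)$ is finite in case (T).
Part (b) is due to Miniowitz \cite{Mi}. Part (c) is Harnack's inequality
\cite[Chapters 6 and 14]{HKM}, and part (d) can be found in
\cite[Lemma~3.4]{B06}. As usual, $M(r,f)=\max_{|x|=r}|f(x)|$.

\begin{lemma}\label{known}
Let $f$ satisfy {\rm(T)}, let $G\subset\R^d$ be a domain, and let
$\mathcal F$ be a family of quasiregular maps $g:G\to\R^d$ with
$K_I(g)\le K$.

{\rm(a)} All but finitely many values are taken infinitely often by $f$.

{\rm(b)} There exists $q=q(d,K)\in\N$ such that $\mathcal F$ is normal if
each $g\in\mathcal F$ omits $q$ points whose chordal distances from one
another and from $\infty$ exceed a fixed positive constant. Each limit
map is then either finite everywhere or identically $\infty$.

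{\rm(c)} If $S\subset G$ is compact, then there exists $C=C(d,K,G,S)$
such that $\max_S\log|g|\le C\min_S\log|g|$ whenever $g\in\mathcal F$ and
$|g|>1$ in $G$.

{\rm(d)} $\log M(r,f)/\log r\to\infty$ as $r\to\infty$.
\end{lemma}

\begin{lemma}\label{cover}
Let $f$ satisfy {\rm(T)}, let $m\in\N$ and let $a\notin E(f)$. Then there
is an $m$-fold covering set whose interior contains a non-periodic point
of $O^-(a)$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of non-periodic points in $O^-(a)$. Since $O^-(a)$
contains at most one cycle, $Y$ is infinite. Also $f^{-1}(Y)\subset Y$.

First suppose that there are arbitrarily large $r$ such that
\begin{equation}\label{surround}
 \min_{|x|=r}|f(x)|>r.
\end{equation}
For such $r$, the image of the sphere $\{|x|=r\}$ does not meet
$Q=\overline B(0,r)$. It therefore surrounds all points of $Q$ the same
number of times, in the sense of topological degree, and so all points of
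$Q$ have the same number of preimages in $Q$. By Lemma~\ref{known}(a),
some $y\in Y$ has infinitely many preimages. We take $r$ so large that
$B(0,r)$ contains $y$ and $m$ of its preimages. Then $Q$ is as required.

Now suppose that \eqref{surround} fails for all large $r$. Put
$q=q(d,K_I(f))$ and $p=2m+4q$, and consider the disjoint shells and
rescaled maps
\[
 A_j=\{x:3j-1\le|x|\le3j+1\},\quad 1\le j\le p,\qquad f_R(x)=f(Rx)/R.
\]
On the sphere $\{|x|=3j\}$, the minimum of $|f_R|$ remains bounded as
$R\to\infty$, whereas its maximum tends to $\infty$, by
Lemma~\ref{known}(d). So no sequence of these maps with $R\to\infty$ is
normal in the interior of $A_j$. By Lemma~\ref{known}(b), if $R$ is large
then each set $f_R(A_j)$ contains all but at most $q$ of the $p$ shells.

Call a shell {\it good} if it lies in at least $p/2$ of the sets
$f_R(A_j)$. There are at most $pq$ pairs $(j,k)$ with
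$A_k\not\subset f_R(A_j)$, so all but at most $2q$ shells are good. Each
good shell therefore lies in the images of at least $p/2-2q=m$ good
shells. Hence the union $Q$ of the sets $RA_k$, with $A_k$ good, is an
$m$-fold covering set.

It remains to show that, for large $R$, the interior of each $RA_j$ meets
$Y$. If not, then there are $j$ and a sequence $R\to\infty$ for which the
maps $x\mapsto f(Rx)$ omit $Y$ in the interior of $A_j$. By
Lemma~\ref{known}(b), these maps tend to $\infty$ locally uniformly there.
Lemma~\ref{known}(c) then gives
\[
 \log M(3jR,f)\le C\log\min_{|x|=3jR}|f(x)|\le C\log(3jR),
\]
which contradicts Lemma~\ref{known}(d).
\end{proof}

\section{The distribution of preimages}

Throughout this section, $f$ satisfies (T) or (C), and $Q$ is an $m$-fold
covering set with $m>K_I(f)$. For each $y\in Q$ we fix a list $P(y)$ of
$m$ preimages of $y$ in $Q$, in which each point $x$ occurs at most
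$i(x,f)$ times. For $a\in Q$ we define probability measures on $Q$ by
\[
 \mu_{0,a}=\delta_a,\qquad
 \mu_{n+1,a}=\frac1m\sum_y\mu_{n,a}(\{y\})\sum_{x\in P(y)}\delta_x .
\]
Then $\mu_{n,a}$ is carried by $f^{-n}(a)$, its mass at $x$ is at most
$i(x,f^n)/m^n$, and it is the image of $\mu_{n+1,a}$ under $f$. If $N(W)$
denotes the largest number of entries of a single list which lie in a set
$W$, then $0\le N(W)\le m$ and
\begin{equation}\label{step}
 \mu_{n+1,a}(W)\le\frac{N(W)}m\,\mu_{n,a}(f(W)).
\end{equation}
The following estimate is the basis of all our results.

\begin{lemma}\label{mass}
Let $K_I(f)<K<m$ and put $\beta=(d-1)\log m/\log K$. Then there exists
$A>0$, depending only on $f$, $Q$, $m$ and $K$, with the following
property. Suppose that $a_j\in Q$, $a_j\to a$, $n_j\to\infty$ and
$\mu_{n_j,a_j}\to\nu$ weakly, and that
\begin{equation}\label{hyp}
 a\text{ does not lie in a cycle whose points all have index at least }m.
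\end{equation}
Then $\nu$ satisfies \eqref{gauge}.
\end{lemma}

\begin{proof}
Take $T$ from Lemma~\ref{holder}, with $S=\{x:\dist(x,Q)\le1\}$, and put
$\gamma=\log m/\log K>1$. It is enough to show that
\begin{equation}\label{goal}
 \limsup_{j\to\infty}\mu_{n_j,a_j}(D(x,t))\le(T/t)^\gamma,
 \quad\text{for }x\in X,\ t>T,
\end{equation}
since \eqref{gauge} then holds with $A=T^\gamma$.

We define balls $D_k=D(f^k(x),t_k)$, starting with $t_0=t$. As long as
$t_k>T$ and $N_k=N(D_k)\ge1$, we put
\[
 t_{k+1}=N_kt_k/K.
\]
In this situation $D_k$ meets $Q$, so its centre is in $S$, and
$f(D_k)\subset D_{k+1}$ by Lemma~\ref{holder}. Thus, by \eqref{step},
whenever $D_k$ is defined we have
\begin{equation}\label{prod}
 \mu_{n,b}(D_0)\le\frac{N_0\cdots N_{k-1}}{m^k}\,\mu_{n-k,b}(D_k),
 \quad\text{for }n\ge k,\ b\in Q.
\end{equation}

If the process stops because $t_k\le T$, then \eqref{goal} follows from
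\eqref{prod}, since $m=K^\gamma$ and so
\[
 \frac{N_0\cdots N_{k-1}}{m^k}
 \le\left(\frac{N_0\cdots N_{k-1}}{K^k}\right)^\gamma
 =\left(\frac{t_k}t\right)^\gamma\le\left(\frac Tt\right)^\gamma .
\]
If it stops because $N_k=0$, then $\mu_{n,b}(D_0)=0$ for $n>k$. If it
never stops and $N_k<m$ for infinitely many $k$, then the fraction in
\eqref{prod} tends to $0$. So \eqref{goal} holds in these cases too.

Finally, suppose that $N_k=m$ for all large $k$. Then $t_k\to\infty$, so
the radii of the balls $D_k$ tend to $0$. Let $Z$ be the set of limit
points of the sequence $(f^k(x))$, which lies in $S$. Then $Z$ is compact
and $f(Z)=Z$. Every neighbourhood of a point $z\in Z$ contains a ball
$D_k$ with $N_k=m$, so $i(z,f)\ge m$. By Lemma~\ref{finite}, $Z$ is a
finite union of cycles, and so $a\notin Z$, by \eqref{hyp}. Hence
$a_j\notin D_{n_j}$ for large $j$. Since $f^{n_j}(D_0)\subset D_{n_j}$,
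this gives $\mu_{n_j,a_j}(D_0)=0$ and completes the proof.
\end{proof}

We exploit \eqref{gauge} by means of Sobolev functions. Let $\Omega=X$ in
case (C), and let $\Omega$ be any open ball containing $Q$ in case (T). We
write $\psi_\Omega$ for the mean value of $\psi$ on $\Omega$.

\begin{lemma}\label{trace}
Let $\nu$ be a probability measure on $Q$ which satisfies \eqref{gauge}
with $\beta>d-1$. Then the support of $\nu$ has positive capacity, and
\[
 \left|\int\psi\,d\nu-\psi_\Omega\right|
 \le C\|\nabla\psi\|_{L^d(\Omega)}
\]
for all continuous $\psi\in W^{1,d}(\Omega)$, where
$C=C(Q,\Omega,A,\beta)$.
\end{lemma}

\begin{proof}
Wolff's inequality (see \cite{HW} or \cite[Section~4.5]{AH}) states that
the norm of a positive measure $\nu$, as a functional on $W^{1,d}(\R^d)$,
is at most a constant multiple of
\[
 \left(\int\!\!\int_0^1\nu(B(x,r))^{1/(d-1)}\,\frac{dr}r\,d\nu(x)
 \right)^{(d-1)/d}.
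\]
Since $\beta>d-1$, this is bounded in terms of $d$, $A$ and $\beta$. Using
a partition of unity, we obtain
$|\int\psi\,d\nu|\le C\|\psi\|_{W^{1,d}(\Omega)}$. So $\nu$ vanishes on
compact sets of capacity zero. The stated estimate follows on replacing
$\psi$ by $\psi-\psi_\Omega$ and using Poincar\'e's inequality.
\end{proof}

For a non-constant quasiregular map $g:X\to X$ and
$\varphi\in C_c^\infty(X)$, put
\[
 g_*\varphi(y)=\sum_{g(x)=y}i(x,g)\varphi(x).
\]
This function is continuous, vanishes outside $g(\supp\varphi)$ and
belongs to $W^{1,d}(X)$; see \cite[Chapter~14]{HKM}. The following
estimates are of a standard type.

\begin{lemma}\label{push}
Let $g$ and $\varphi$ be as above.

{\rm(a)} If $\varphi\ge0$ and $\psi=(1+g_*(\varphi^d))^{1/d}$, then
$\|\nabla\psi\|_d^d\le K_I(g)\|\nabla\varphi\|_d^d$.

{\rm(b)} If $X$ is closed, then
$\|\nabla g_*\varphi\|_d^d\le(\deg g)^{d-1}K_I(g)\|\nabla\varphi\|_d^d$.
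\end{lemma}

\begin{proof}
Put $u=|\nabla\varphi|/\ell(Dg)$ and $v(y)=\sum_{g(x)=y}u(x)^d$. By a
change of variables,
\[
 \int v=\int u^d\det Dg\le K_I(g)\|\nabla\varphi\|_d^d .
\]
Outside the closed null set $g(B_g\cap\supp\varphi)$, the function
$g_*\varphi$ is locally a finite sum of compositions of $\varphi$ with
quasiconformal inverse branches of $g$, and similarly for
$g_*(\varphi^d)$. So, by H\"older's inequality, almost everywhere we have
\[
 |\nabla\psi|\le\psi^{1-d}\sum\varphi^{d-1}u\le v^{1/d}
\]
in part (a), and
\[
 |\nabla g_*\varphi|\le\sum u\le(\deg g)^{(d-1)/d}v^{1/d}
\]
in part (b), the sums being over the fibre. The lemma follows on
integrating the $d$th powers.
\end{proof}

\section{Proofs of Theorems 1, 2 and 3}

Let $f$ satisfy (T) or (C). We say that an open set $U$ {\it blows up} if
every compact subset of $X\setminus E(f)$ lies in $f^n(U)$ for all large
$n$. Let $J^*$ be the set of points all of whose neighbourhoods blow up.
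Then $J^*$ is closed. Since $f$ is open and $E(f)$ is finite,
\begin{equation}\label{Jstar}
 f^{-1}(J^*)\subset J^*\quad\text{and}\quad J^*\subset J(f).
\end{equation}
We show that $J^*$ is large by comparing the growth rates $m^n$ and
$K_I(f)^n$. This comparison was used in \cite{B13} and \cite{BN} to show
that $J(f)\ne\emptyset$.

\begin{lemma}\label{slow}
Suppose that the open set $U$ does not blow up. Let
$\varphi\in C_c^\infty(U)$ be non-negative and let $S$ be compact. Then
\[
 \int_S(f^k)_*(\varphi^d)=O(K_I(f)^k)\quad\text{as }k\to\infty.
\]
\end{lemma}

\begin{proof}
There are $n_j\to\infty$ and points $a_j\to a\notin E(f)$ such that
\begin{equation}\label{omit}
 a_j\notin f^{n_j}(U).
\end{equation}
We may assume that these points lie in an $m$-fold covering set $Q$, with
$m>K_I(f)$, and that \eqref{hyp} holds. In case (C) we take $Q=X$ and
$m=\deg f$, and note that a cycle whose points all have index $m$ lies in
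$E(f)$. In case (T), Lemma~\ref{cover} gives $Q$ and a non-periodic
interior point $b$ of $Q$ such that $f^l(b)=a$, for some $l$. Since $f^l$
is open, for large $j$ there are $b_j\to b$ with $f^l(b_j)=a_j$. We then
replace $a$, $a_j$ and $n_j$ by $b$, $b_j$ and $n_j-l$.

For each $k$, let $\nu_k$ be a weak limit point of the sequence
$(\mu_{n_j-k,a_j})_j$. By Lemma~\ref{mass}, the measures $\nu_k$ satisfy
\eqref{gauge} with the same constants $A$ and $\beta>d-1$. By
\eqref{omit}, $\nu_k$ gives no mass to the open set $f^k(U)$. So the
functions
\[
 \psi_k=\bigl(1+(f^k)_*(\varphi^d)\bigr)^{1/d}
\]
satisfy $\int\psi_k\,d\nu_k=1$. Also
$\|\nabla\psi_k\|_d=O(K_I(f)^{k/d})$, by Lemma~\ref{push}(a). Taking
$\Omega\supset S$ in Lemma~\ref{trace}, we find that
$(\psi_k)_\Omega=O(K_I(f)^{k/d})$. By Poincar\'e's inequality, the same
bound holds for $\|\psi_k\|_{L^d(\Omega)}$, as required.
\end{proof}

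\begin{lemma}\label{typical}
Let $Q$ be an $m$-fold covering set with $m>K_I(f)$. Then there exists
$a\in Q$, satisfying \eqref{hyp}, such that every weak limit point of
$(\mu_{n,a})$ is supported in $J^*$.
\end{lemma}

\begin{proof}
We can cover $X\setminus J^*$ by countably many sets $\{\varphi>0\}$,
where each $\varphi$ is as in Lemma~\ref{slow}. For each of them, the
function $\sum_nm^{-n}(f^n)_*(\varphi^d)$ is integrable over $Q$. So, for
almost every $a\in Q$ and all these $\varphi$,
\[
 \int\varphi^d\,d\mu_{n,a}\le m^{-n}(f^n)_*(\varphi^d)(a)\to0
 \quad\text{as }n\to\infty.
\]
Since $Q$ has positive measure, we can choose such a point $a$ outside
$B_f$. Then \eqref{hyp} holds, because $m\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Take an $m$-fold covering set with $m>K_I(f)$. By Lemmas~\ref{typical},
\ref{mass} and~\ref{trace}, the set $J^*$ has positive capacity. By
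\eqref{Jstar}, the open set $X\setminus J^*$ is mapped into itself, so its
forward orbit omits $J^*$. Hence it contains no point of $J(f)$. Thus
$J(f)=J^*$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Part (c) follows from Lemmas~\ref{typical}, \ref{mass} and~\ref{trace},
since $K$ can be taken arbitrarily close to $K_I(f)$, with $m=\deg f$ in
case (C) and $m$ arbitrarily large in case (T). Part (a) follows from
Theorem~\ref{T1}, with $L=\{a\}$, and the fact that $J(f)=J^*$ is closed
and backward invariant.

To prove (b), let $U$ be an open set meeting $J(f)$. By (c), there are two
distinct points in $J(f)\setminus E(f)$. Both lie in $f^n(U)$ for large
$n$, so $U$ contains two points of $J(f)$. Hence $J(f)$ is perfect. Also,
$\bigcup_nf^{pn}(U)\supset X\setminus E(f)$, so $J(f)\subset J(f^p)$. The
reverse inclusion is immediate from the definition.
\end{proof}

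The next proof uses the fact that the normalised operator $f_*$ contracts
a Sobolev norm. For this method, see \cite{DS} and \cite{OP}.

\begin{proof}[Proof of Theorem~\ref{T3}]
Take $Q=X$ and $m=\deg f$. The measures in \eqref{equi} are then the
measures $\mu_{n,a}$. For $\varphi\in C^\infty(X)$, put
$\varphi_k=m^{-k}(f^k)_*\varphi$, so that
\begin{equation}\label{balance}
 \int\varphi\,d\mu_{n,a}=\int\varphi_k\,d\mu_{n-k,a},
 \quad\text{for }n\ge k.
\end{equation}
Suppose that $a_j\to a\notin E(f)$, $n_j\to\infty$ and
$\mu_{n_j,a_j}\to\nu$. Let $\nu_k$ be a weak limit point of
$(\mu_{n_j-k,a_j})_j$. Then $\int\varphi\,d\nu=\int\varphi_k\,d\nu_k$. So,
by Lemmas~\ref{mass}, \ref{trace} and~\ref{push}(b),
\[
 \left|\int\varphi\,d\nu-(\varphi_k)_X\right|
 \le C\left(\frac{K_I(f)}m\right)^{k/d}\|\nabla\varphi\|_d\to0
 \quad\text{as }k\to\infty.
\]
Thus $\nu$ is a measure $\mu$ which does not depend on the sequences
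$(a_j)$ and $(n_j)$. By compactness, \eqref{equi} holds uniformly on
compact subsets of $X\setminus E(f)$.

The measure $\mu$ is invariant, since $f$ maps $\mu_{n+1,a}$ to
$\mu_{n,a}$. It satisfies \eqref{gauge} and so has no atoms. Hence
\eqref{equi} fails for $a\in E(f)$. By Lemma~\ref{typical}, $\mu$ is
supported in $J(f)$. Conversely, suppose that $\varphi\ge0$ and that
$\varphi$ is positive at a point of $J(f)$. Take a compact set
$L\subset X\setminus E(f)$ with $\mu(L)>0$. By Theorem~\ref{T1}, we have
$\varphi_k>0$ on $L$ for large $k$. So, by \eqref{balance},
$\int\varphi\,d\mu=\int\varphi_k\,d\mu>0$. Therefore the support of $\mu$
is $J(f)$.
\end{proof}

\section{Entropy}

Ha\"{\i}ssinsky and Pilgrim \cite{HP} bounded the entropy of an expanding
branched covering below by the logarithm of the degree minus the average
of the logarithm of the local index. We use an argument of this kind,
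together with the following bound for that average. It is similar in
spirit to Przytycki's theorem \cite{Pr} that Lyapunov exponents on the
Julia set of a rational map are non-negative.

\begin{lemma}\label{index}
Let $f$ satisfy {\rm(T)} or {\rm(C)}, and let $\nu$ be an invariant
probability measure with compact support in $J(f)$. Then, for
$\nu$-almost every $x$,
\[
 \chi(x)=\lim_{k\to\infty}\frac1k\sum_{j=0}^{k-1}\log i(f^j(x),f)
 \le\log K_I(f).
\]
\end{lemma}

\begin{proof}
The limit exists almost everywhere, by Birkhoff's theorem. Suppose that
$x\in\supp\nu$ and $\chi(x)>\log K>\log K_I(f)$. Take $T$ from
Lemma~\ref{holder}, with $S=\supp\nu$, and put
\[
 t_k=t\prod_{j=0}^{k-1}\frac{i(f^j(x),f)}K .
\]
Then $t_k\to\infty$ and, if $t$ is large, $t_k\ge T$ for all $k\ge0$. By
induction, Lemma~\ref{holder} gives $f^k(D(x,t))\subset D(f^k(x),t_k)$. So
the diameters of the images of $D(x,t)$ tend to $0$, which contradicts
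Theorem~\ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
It is enough to show that $h(f)\ge\log(m/K)$ whenever there is an $m$-fold
covering set and $m>K>K_I(f)$. Take $a$ from Lemma~\ref{typical} and let
$\nu$ be a weak limit point of the averages
$\frac1n\sum_{j=1}^n\mu_{j,a}$. Then $\nu$ is invariant, and its support
$\Lambda$ is a compact forward invariant subset of $J(f)$.

Let $N_\epsilon(x)$ be the largest number of times that $f$ takes one
value in $B(x,\epsilon)$. This function is lower semicontinuous, is
bounded on $\Lambda$, and decreases to $i(x,f)$ as $\epsilon\to0$.
Consider the open sets
\[
 W_k(x)=\{z:\dist(f^j(z),f^j(x))<\epsilon,\text{ for }0\le j<k\}.
\]
Applying \eqref{step} $k$ times and passing to the limit, we obtain
\[
 \nu(W_k(x))\le m^{-k}\prod_{j=0}^{k-1}N_\epsilon(f^j(x)).
\]
As $\epsilon$ decreases to $0$ through a sequence, the Birkhoff limits of
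$\log N_\epsilon$ decrease almost everywhere to $\chi$. So, by
Lemma~\ref{index}, there are $\epsilon>0$, $k_0\in\N$ and
$Z\subset\Lambda$ with $\nu(Z)>0$ such that
\[
 \nu(W_k(x))\le(K/m)^k,\quad\text{for }x\in Z,\ k\ge k_0.
\]
The sets $W_k(x)$, for $x$ in a maximal $(k,\epsilon)$-separated subset of
$Z$, cover $Z$. Such a subset therefore has at least $\nu(Z)(m/K)^k$
points. Hence the entropy of $f$ on $\Lambda$ is at least $\log(m/K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C5}]
Suppose that $K_I(f^p)\le K$ for all $p\in\N$. Then $f^p$ satisfies (C)
for all large $p$. Fix one such $p$, and let $\mu$ be the measure given by
Theorem~\ref{T3} for $f^p$. We have $E(f^p)=E(f)$, so this set is finite
and \eqref{equi} fails on it. If $a\notin E(f)$ and $0\le l<p$, then
$f^{-l}(a)$ does not meet $E(f)$, by \eqref{Eset}, and $\mu_{np+l,a}$ is a
fixed convex combination of the measures $\mu_{np,b}$ with
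$b\in f^{-l}(a)$. This proves (a). It also shows that $\mu$ is invariant
under $f$ and does not depend on $p$.

Now we apply Lemma~\ref{index} and Theorem~\ref{T4} to $f^p$, and obtain
\[
 p\int\log i(x,f)\,d\mu(x)=\int\log i(x,f^p)\,d\mu(x)\le\log K
\]
and
\[
 p\,h(f)=h(f^p)\ge p\log\deg f-\log K.
\]
Letting $p\to\infty$ gives (b) and, together with \eqref{upper}, gives
(c).
\end{proof}

\section{Examples}

We end by showing that condition (C) is sharp and that it places no
restriction on the local behaviour of a map.

{\bf Example 1}\quad For an integer $m\ge2$, let $w$ be the winding map of
the sphere $\R^d\cup\{\infty\}$, given in cylindrical coordinates by
$w(r,\theta,z)=(r,m\theta,z)$. Then $\deg w=K_I(w)=m$. Since $|w(x)|=|x|$,
the Julia set of $w$ is empty, and points with different norms have no
common limiting distribution of preimages.

The map $f=w/2$, which is essentially an example of Shub \cite{Sh}, also
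has $\deg f=K_I(f)=m$. All finite orbits tend to $0$, so $h(f)=0$, and
$J(f)=\{\infty\}$ is neither perfect nor of positive capacity. Thus
Theorems~\ref{T2} and~\ref{T3} can fail when $\deg f=K_I(f)$, and the
entropy can vanish.

{\bf Example 2}\quad Let $g$ be a uniformly quasiregular map of the sphere
of degree at least two. Such maps exist in every dimension \cite{IM}. Let
$\phi$ be any non-constant quasiregular map of the sphere, and put
$f=\phi\circ g^p$. As $p\to\infty$, the dilatation of $f$ remains bounded
and its degree tends to $\infty$. So Theorems~\ref{T1}--\ref{T4} apply to
$f$ for large $p$, however irregular $\phi$ and its branch set may be.

{\it Remark.} We do not know whether the bound in Theorem~\ref{T4} can be
improved to $h(f)\ge\log\deg f$ for every map satisfying (C). The proof
shows that it can be whenever $\mu(B_f)=0$.

\end{document}
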